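# The Wong–Zakai theorem in Banach spaces: the trace class is the only obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Banach spaces in which the Wong–Zakai theorem holds for infinite-dimensional noise. They are exactly the spaces that do not contain the trace classes $S_1^n$ uniformly. In every such space, including $L^1$ and all spaces of nontrivial type, we solve stochastic differential equations driven by Wiener and Lévy processes, prove an invariance principle for equations driven by random walks, and identify the correction term. Polygonal approximations converge at a polynomial rate. In every other space there is a smooth equation, driven by a Hilbert space-valued Wiener process, whose approximations diverge even after recentring.

## 1. Introduction

The state space of an infinite-dimensional stochastic differential equation (SDE) is dictated by the model, and it is often not a Hilbert space. Densities live in $L^1$, fields in spaces of continuous functions, and quantum states in the trace class. In a general Banach space a bounded adapted process need not have an Itô integral (Yor [26]). Ordinary differential equations, however, make sense in every Banach space. It is therefore natural to smooth the noise and ask whether the solutions converge.

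Let $E$ and $F$ be separable real Banach spaces. Let $W$ be a Wiener process in $F$, and $W^n$ its linear interpolation at the times $k/n$. For a smooth map $f:F\times E\to L(F,E)$, consider
$$\dot X^n_t=f(W^n_t,X^n_t)\,\dot W^n_t,\qquad X_0^n=x_0. \tag{1.1}$$
Wong and Zakai [25] discovered, in dimension one, that the limit solves an Itô equation with an extra drift:
$$dX=f(W,X)\,dW+g(W,X)A\,dt,\qquad A=\tfrac12\,\mathbb E[W_1\otimes W_1]. \tag{1.2}$$
Here $g(z)$ is the bilinear map
$$g(z)(w,w')=\big(Df(z)[(w,f(z)w)]\big)w'. \tag{1.3}$$

Stroock and Varadhan [23] treated several dimensions. Nakao and Yamato [18] allowed semimartingale noise and coefficients that depend on the noise, as in (1.1). Other approximations produce other correction terms (see Sussmann [24]). Kurtz and Protter [12] placed these results in a general theory of weak convergence. Building on their infinite-dimensional work [13], Ganguly [7] derived the general correction term for Hilbert space-valued semimartingales and Hilbert–Schmidt coefficients. For finite-dimensional random walks and Lévy processes, see also [1, 3].

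Beyond Hilbert spaces there have been two main approaches. The first restricts $E$ so that martingale inequalities are available. Brzeźniak and Carroll [2] proved a Wong–Zakai theorem in spaces of martingale type 2. Stochastic equations in UMD spaces are studied in [19], and Lê [14] developed stochastic sewing in spaces of nontrivial martingale type. Each of these hypotheses forces $E$ to be superreflexive. An integral that avoids geometric hypotheses on the space is proposed in [10].

The second approach uses Lyons' rough paths [17] and restricts the noise. Its basic result is the following (see also Dereich [5]).

**Theorem 1.1** (Ledoux, Lyons and Qian [15]). *Suppose that a tensor norm on $F\otimes F$ is exact for $W$. That is, for independent copies $G_i$ of $W_1$ and some $\alpha<1$,*
$$\mathbb E\Big|\sum_{i\le N}G_{2i-1}\otimes G_{2i}\Big|\le CN^\alpha .$$
*Then the dyadic interpolations of $W$ converge as rough paths for that norm.*

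To cover all smooth coefficients in this way one needs the projective norm. For that norm the area can diverge even when $F$ is a Hilbert space. Neither approach says where the Wong–Zakai theorem is true and where it is false.

The aim of this paper is to answer that question. Write $S_1^n$ for the $n\times n$ matrices with the trace norm.

**Theorem 1.2.** *For a separable Banach space $E$ the following are equivalent.*

* (a) *$E$ does not contain the spaces $S_1^n$ uniformly.*
* (b) *For every $F$, every Wiener process in $F$, and every bounded $f$ with three bounded derivatives, the solutions of (1.1) converge uniformly on $[0,1]$ in probability.*
* (c) *For every Wiener process in $\ell_2$, and every bounded smooth $f$ with all derivatives bounded, there are $c_n\in E$ such that a subsequence of $X^n_1-c_n$ is bounded in probability.*

*In that case the limit in* (b) *is the unique solution of (1.2), and the error is $O_{\mathbb P}(n^{\alpha-1})$ for some $\alpha<1$ depending only on $E$.*

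Condition (a) holds in every space of nontrivial type, in $L^1$ and its subspaces, and in every Banach lattice of finite cotype. It fails in $S_1$, $c_0$ and $C[0,1]$. The positive results do not require Gaussian noise. They cover Lévy processes, random walks, and concatenations of independent random curves, with the general correction term. We do not treat arbitrary semimartingale drivers, so they complement the theorems of [7] and do not contain them.

The proof has a geometric part and an analytic part. The geometric part shows that (a) forces cancellation in $\sum_iB(\xi_i,\xi_i')$ for every bilinear map $B$ into $E$ and i.i.d. centred vectors $\xi_i,\xi_i'$. It follows the pattern of Pisier's theorem [20] that a space without copies of $\ell_1^n$ has nontrivial type. The additional ingredient is that permutations of many coordinates imitate all rotations of a few.

The analytic part needs no rough path. It suffices to bound the area after applying one bilinear map at a time, because the map that occurs in the equation is independent of future increments. We borrow the dyadic decomposition of the area from [15], the discrete sewing argument from [17, 4, 8], and the use of conditional moments from Friz, Hocquet and Lê [6].

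Section 2 contains the geometry, and Section 3 applies it to iterated sums. Section 4 collects the lemmas on Euler schemes. The main theorems are proved in Section 5, which closes with examples. Standard facts are listed in the Appendix.

## 2. Banach spaces without the trace class

We write $|\cdot|$ for the norms of $E$ and $F$, and $\|Y\|_{L^2}=(\mathbb E|Y|^2)^{1/2}$. For matrices, $\langle a,a'\rangle=\operatorname{tr}(a^Ta')$.

**Definition 2.1.** $E$ *contains $S_1^n$ uniformly* if there are $c>0$ and linear maps $u_n:S_1^n\to E$, $n\ge1$, with $c\|a\|_{S_1}\le|u_n(a)|\le\|a\|_{S_1}$.

### 2.1 A dichotomy

Call a linear map $u:S_1^N\to L^2(\Omega;E)$ *invariant* if $\|u(\Pi a\Pi')\|_{L^2}=\|u(a)\|_{L^2}$ for all $a$ and all signed permutation matrices $\Pi,\Pi'$. Put
$$\lambda_N=\sup\{\|u(I_N)\|_{L^2}:\ u\text{ invariant},\ \|u\|\le1\},$$
where the probability space is arbitrary. Clearly $\lambda_N\le N$.

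**Lemma 2.2.** *Given $n$ and $\varepsilon>0$, there are $N\ge2$ and a contraction $V:\mathbb R^n\to\mathbb R^N$ with the following property. For every orthogonal $n\times n$ matrix $O$, some permutation matrix $\Pi$ satisfies $\|V^T\Pi V-O\|_{op}\le\varepsilon$.*

**Proof.** Let $\mu$ be the uniform law on the sphere of radius $\sqrt n$. Choose points $z_1,\dots,z_N$ on this sphere whose empirical measure is within $\delta$ of $\mu$ in the quadratic Wasserstein distance. Put $V_0x=N^{-1/2}(\langle z_i,x\rangle)_{i\le N}$. Then $V_0^TV_0\to I_n$ as $\delta\to0$.

Since $\mu$ is rotation invariant, the empirical measures of $(z_i)$ and $(O^Tz_i)$ are within $2\delta$ of each other. By Birkhoff's theorem an optimal coupling is given by a permutation $\pi$, so
$$N^{-1}\sum_i|z_{\pi(i)}-O^Tz_i|^2\le4\delta^2.$$
Hence $\|\Pi V_0-V_0O\|_{op}\le2\delta$ for the corresponding matrix $\Pi$. Take $\delta$ small and $V=V_0/\|V_0\|_{op}$. ∎

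**Theorem 2.3.** *If $E$ does not contain $S_1^n$ uniformly, then $\lambda_N\le CN^\beta$ for some $\beta<1$.*

**Proof.** *Step 1: one strict inequality is enough.* Let $u$ be an invariant contraction on $S_1^{NM}$, and view matrices as sums of Kronecker products. For unit vectors $x,y\in\mathbb R^N$, the map $a\mapsto u(xy^T\otimes a)$ is an invariant contraction on $S_1^M$. Thus $\|u(xy^T\otimes I_M)\|_{L^2}\le\lambda_M$. So the invariant map $a\mapsto u(a\otimes I_M)$ has norm at most $\lambda_M$, and
$$\lambda_{NM}\le\lambda_N\lambda_M .$$

Suppose that $\lambda_{N_0}<N_0$ for some $N_0\ge2$, and choose $\beta\in(0,1)$ with $\lambda_{N_0}\le N_0^\beta$. If $N_0^k\le N<N_0^{k+1}$, then $I_N$ is a sum of at most $N_0$ diagonal projections of rank at most $N_0^k$. Each is the average of two sign matrices in a diagonal block of size $N_0^k$. The restriction of an invariant map to such a block is invariant. Hence $\lambda_N\le N_0\lambda_{N_0}^k\le N_0N^\beta$.

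It remains to show that if $\lambda_N=N$ for all $N\ge2$, then $E$ contains $S_1^n$ uniformly.

*Step 2: an embedding into $L^2(\Omega;E)$.* Fix $n$ and $\varepsilon$, and take $N,V$ from Lemma 2.2. Choose an invariant contraction $u$ with $\|u(I_N)\|_{L^2}\ge N-\varepsilon^2/2$. Put $j(a)=u(VaV^T)$, a contraction on $S_1^n$.

Given $a$, choose an orthogonal $O$ with $\langle O,a\rangle=\|a\|_{S_1}$, and let $\Pi$ correspond to $O$. By the Hahn–Banach theorem there is a matrix $M$ with
$$\langle M,\cdot\rangle\le\|u(\cdot)\|_{L^2},\qquad\langle M,\Pi\rangle=\|u(\Pi)\|_{L^2}\ge N-\varepsilon^2/2 .$$
The first condition gives $\|M\|_{op}\le1$. Therefore $\|M-\Pi\|_{HS}^2\le2N-2\langle M,\Pi\rangle\le\varepsilon^2$, and
$$\|j(a)\|_{L^2}\ge\langle V^TMV,a\rangle\ge(1-2\varepsilon)\|a\|_{S_1}.$$

*Step 3: an embedding into $E$.* Apply Step 2 with $n+1$ in place of $n$. Regard $S_1^n$ as the upper left corner, and let $e$ be the last diagonal matrix unit. Put $\rho=|j(e)|$, and $\rho_a=|j(a)|$ for $a$ in the unit sphere of $S_1^n$.

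Since $\|a+e\|_{S_1}=2$, we have $\|\rho+\rho_a\|_{L^2}\ge2(1-2\varepsilon)$. The parallelogram law gives $\mathbb E(\rho-\rho_a)^2\le16\varepsilon$. Let $\mathcal N$ be a finite $\frac1{10}$-net of the sphere. For small $\varepsilon$,
$$\mathbb E\sum_{a\in\mathcal N}(\rho-\rho_a)^2<\tfrac1{100}\,\mathbb E\rho^2 .$$
So there is an $\omega$ with $\rho(\omega)>0$ and $|\rho_a(\omega)-\rho(\omega)|\le\rho(\omega)/10$ for all $a\in\mathcal N$. By the usual net argument, the linear map $v(a)=j(a)(\omega)/\rho(\omega)$ satisfies $\frac79\|a\|_{S_1}\le|v(a)|\le\frac{11}9\|a\|_{S_1}$. ∎

### 2.2 Sums of independent products

From now until Theorem 5.5, **we assume that $E$ does not contain $S_1^n$ uniformly**. We fix $\alpha$ with $\max(\beta,\frac12)<\alpha<1$. The letter $B$ always denotes a bounded bilinear map $F\times F\to E$, which we also let act on tensors.

**Corollary 2.4.** *Let $\xi_1,\dots,\xi_N,\xi_1',\dots,\xi_N'$ be i.i.d. centred vectors in $F$ with $\|\xi_1+\dots+\xi_m\|_{L^2}\le\sigma\sqrt m$ for $m\le N$. Then, with $C$ depending only on $E$ and $\alpha$,*
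$$\Big\|\sum_{i\le N}B(\xi_i,\xi_i')\Big\|_{L^2}\le C\|B\|\sigma^2N^\alpha .$$

**Proof.** Take independent random signs $\epsilon_i,\epsilon_j'$. The map $u(a)=\sum_{i,j}a_{ij}B(\epsilon_i\xi_i,\epsilon_j'\xi_j')$ is invariant. By symmetrization, the left side is at most $2\|u(I_N)\|_{L^2}$.

Let $x$ be a unit vector with $x_1\ge\dots\ge x_N\ge x_{N+1}=0$. Summation by parts gives
$$\Big\|\sum_ix_i\epsilon_i\xi_i\Big\|_{L^2}\le2\sigma\sum_m(x_m-x_{m+1})\sqrt m\le2\sigma\sum_m\frac{x_m}{\sqrt m}\le2\sigma\sqrt{1+\log N}.$$
By symmetry the final bound holds for every unit vector. Independence of the two families then gives $\|u\|\le4\|B\|\sigma^2(1+\log N)$. Apply Theorem 2.3. ∎

## 3. Drivers and their iterated sums

**Definition 3.1.** A *driver* is a Lévy process in $F$, or a random walk $U_t=\sum_{k\le nt}\xi_k$ with i.i.d. steps, such that for some $K$
$$\|U_t\|_{L^2}\le K\sqrt t,\qquad0\le t\le1. \tag{3.1}$$

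Every Wiener process is a driver. In a Hilbert space, (3.1) just says that $\|U_1\|_{L^2}\le K$.

We use a filtration satisfying the usual conditions, to which $U$ is adapted and for which $U_{s,t}=U_t-U_s$ is independent of $\mathcal F_s$. We write $\mathbb E_s=\mathbb E(\cdot\,|\mathcal F_s)$. A *mesh* is a number $h\in(0,1]$, required to be a multiple of $1/n$ when $U$ is a random walk. Put $\mathbb T_h=h\mathbb N_0\cap[0,2]$. This grid contains a point of $[1,2]$.

For $s\in\mathbb T_h$ and $s\le t\le2$, define
$$\mathbb U^h_{s,t}=\sum_{r\in\mathbb T_h,\ s\le r<t}U_{s,r}\otimes U_{r,(r+h)\wedge t}.$$
For $u\in\mathbb T_h\cap[s,t]$ we have Chen's relation
$$\mathbb U^h_{s,t}=\mathbb U^h_{s,u}+\mathbb U^h_{u,t}+U_{s,u}\otimes U_{u,t}. \tag{3.2}$$
Throughout, $h'$ denotes a mesh of which $h$ is an integer multiple. By (3.2), $\mathbb U^{h'}-\mathbb U^h$ is additive over the cells of $\mathbb T_h$. On each cell it equals $\mathbb U^{h'}$.

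**Proposition 3.2.** *For $t\in\mathbb T_h$, with $C$ depending only on $E$, $\alpha$ and $K$,*
$$\Big\|\sup_{r\le t}|U_r|\Big\|_{L^2}\le C\sqrt t,\qquad\Big\|\sup_{r\le t}|B\mathbb U^h_{0,r}|\Big\|_{L^2}\le C\|B\|t,$$
$$\Big\|\sup_{r\le t}|B(\mathbb U^{h'}_{0,r}-\mathbb U^h_{0,r})|\Big\|_{L^2}\le C\|B\|h^{1-\alpha}t^\alpha .$$

**Proof.** The mean $\mathbb EU$ has variation at most $Kh$ on each cell. The process $\bar U=U-\mathbb EU$ is a martingale with $\|\bar U_t\|_{L^2}\le C\sqrt t$ for $t\le2$. Doob's inequality gives the first bound. We prove the third for all $h\le2$. The second then follows on replacing $(h',h)$ by $(h,t)$.

Consider a cell $[r,r+h]$ and a time $u$ in it. By summation by parts, replacing $U$ by $\bar U$ changes $\mathbb U^{h'}_{r,u}$ by at most
$$Ch\Big(h+\sup_{r\le v\le r+h}|\bar U_{r,v}|\Big)$$
in the projective norm. The total change in $L^2$ is at most $Cth^{1/2}\le Ch^{1-\alpha}t^\alpha$. So we may assume that $U$ is centred. The process under the supremum is then a martingale, and it suffices to bound it at time $t$.

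Put $N=t/h$ and $k=h/h'$. The tensor to be estimated is
$$\sum_{l\le N}\ \sum_{i<j\le k}\xi_{l,i}\otimes\xi_{l,j},$$
where the $\xi_{l,i}$ are independent copies of $U_{h'}$. By Jensen's inequality we may increase $k$ to a power of two, $2^p<2k$.

Each pair $i<j$ lies in exactly one pair of sibling dyadic blocks. The blocks of length $2^q$ contribute a sum of $N2^{p-q-1}$ terms $\zeta\otimes\zeta'$, whose factors are independent copies of $U_{2^qh'}$. Corollary 2.4 applies with $\sigma^2=C2^qh'$, because $N2^{p-1}h'\le2$. The resulting bound is
$$C\|B\|\sum_{q<p}(N2^{p-q})^\alpha\,2^qh'\le C\|B\|N^\alpha h=C\|B\|h^{1-\alpha}t^\alpha .\qquad∎$$

## 4. Some lemmas

Give $F\times E$ the maximum norm, and identify $E$ with $\{0\}\times E$.

**Condition 4.1.** The map $f:F\times E\to L(F,E)$ is twice Fréchet differentiable. On bounded sets, $f$, $Df$ and $D^2f$ are bounded, and $D^2f$ is $\theta$-Hölder for a fixed $\theta\in(0,1]$. The drift $b:F\times E\to E$ is Lipschitz on bounded sets.

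This condition is assumed from now on. Put $\phi(z)w=(w,f(z)w)$. The map $g$ of (1.3) equals $D\phi\,\phi$, and *its values are bilinear maps into $E$*. This is why no hypothesis on $F$ is needed.

By a *process* we mean an adapted $Z=(U,X)$ with $Z_0=z_0=(0,x_0)$, each of whose paths is of one of two kinds. Either it is càdlàg on $[0,1]$, or it is càdlàg and unbounded on some $[0,\zeta)$ with $\zeta\le1$. In the second case it *explodes*, and we set $|Z_t|=\infty$ for $t\ge\zeta$. Put
$$\sigma_R(Z)=1\wedge\inf\{t:|Z_t|>R\}.$$
Define the Riemann sums
$$I^h_t(Z)=\sum_{r\in\mathbb T_h,\ r<t}\Big[\phi(Z_r)U_{r,(r+h)\wedge t}+b(Z_r)\big((r+h)\wedge t-r\big)\Big],$$
and let $J^h$ be the part containing $\phi$. The *Euler scheme* $Z^h$ is defined recursively by $Z^h=z_0+I^h(Z^h)$.

Smooth cutoff functions need not exist on $E$, so we localize by stopping. **In Lemmas 4.3–4.7, $\tau\le\sigma_R(Z)$ is a stopping time, and $U$, $Z$ and all sums built from them are stopped at $\tau$.** Increments starting at $s$ then vanish on $\{s\ge\tau\}$, while $|Z_s|\le R$ on $\{s<\tau\}$. Constants may depend on $E,\alpha,K,f,b,R$. They never depend on the meshes, on $\tau$, or on the driver except through $K$.

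Let $s<t$ lie in $\mathbb T_h$, and let $B$ be $\mathcal F_s$-measurable. Proposition 3.2 and independence give, for the stopped driver,
$$\mathbb E_s|U_{s,t}|^2\le C(t-s),\qquad\mathbb E_s|B\mathbb U^h_{s,t}|\le C\|B\|(t-s), \tag{4.1}$$
$$\mathbb E_s|B(\mathbb U^{h'}_{s,t}-\mathbb U^h_{s,t})|\le C\|B\|h^{1-\alpha}(t-s)^\alpha. \tag{4.2}$$

Set $Q_{s,t}=Z_{s,t}-\phi(Z_s)U_{s,t}$. We call $Z$ *$L$-controlled on $\mathbb T_h$* if $\mathbb E_s|Q_{s,t}|\le L(t-s)$ for all $s<t$ in $\mathbb T_h$. Sums over $r$ below run over $\mathbb T_h\cap[s,t)$.

**Lemma 4.2** (Discrete sewing). *Let $\kappa>1$. Suppose that $\mathbb E_s|\Xi_{s,u}+\Xi_{u,t}-\Xi_{s,t}|\le\Gamma(t-s)^\kappa$ for all $s<u<t$ in an interval of $\mathbb T_h$. Then on that interval*
$$\mathbb E_s\Big|\sum_r\Xi_{r,r+h}-\Xi_{s,t}\Big|\le C_\kappa\Gamma(t-s)^\kappa .$$
*The same holds with $\mathbb E$ in place of $\mathbb E_s$ in both hypothesis and conclusion.*

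**Proof.** A partition of $[s,t]$ into $k\ge2$ intervals has an interior point whose two neighbours are at most $2(t-s)/(k-1)$ apart. Remove such points one at a time, and use the tower property and $\sum k^{-\kappa}<\infty$. ∎

**Lemma 4.3.** *Put $\Xi_{s,t}=\phi(Z_s)U_{s,t}+g(Z_s)\mathbb U^h_{s,t}$. If $Z$ is $L$-controlled on an interval of $\mathbb T_h$, then on that interval*
$$\mathbb E_s|J^h_{s,t}(Z)-\Xi_{s,t}|\le C(1+L)(t-s)^{3/2}.$$

**Proof.** We have $\sum_r\Xi_{r,r+h}=J^h_{s,t}$. By (3.2),
$$\Xi_{s,u}+\Xi_{u,t}-\Xi_{s,t}=S_{s,u}U_{u,t}+G_{s,u}\mathbb U^h_{u,t}, \tag{4.3}$$
where $G_{s,u}=g(Z_u)-g(Z_s)$ and, with $v=\phi(Z_s)U_{s,u}$,
$$S_{s,u}=\big[\phi(Z_s+v+Q_{s,u})-\phi(Z_s+v)\big]+\int_0^1\big[D\phi(Z_s+rv)-D\phi(Z_s)\big]v\,dr. \tag{4.4}$$
The expression (4.3) vanishes unless $u<\tau$. On that event all arguments lie in a fixed ball, and
$$|S_{s,u}|\le C(|Q_{s,u}|+|U_{s,u}|^2),\qquad|G_{s,u}|\le C(|Q_{s,u}|+|U_{s,u}|).$$
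Apply (4.1), first at time $u$ and then at time $s$. The conditional mean of the norm of (4.3) is at most $C(1+L)(t-s)^{3/2}$. Now use Lemma 4.2. ∎

**Lemma 4.4.** *Let $P=Z-z_0-I^h(Z)$. If $\mathbb E_s|P_{s,t}|\le L_0(t-s)$ on $\mathbb T_h$, then $Z$ is $C(1+L_0)$-controlled on $\mathbb T_h$.*

**Proof.** Let $L(\ell)$ be the least control constant for pairs with $t-s\le\ell$. It is finite because the grid is finite. We have
$$Q_{s,t}=P_{s,t}+(I^h-J^h)_{s,t}+g(Z_s)\mathbb U^h_{s,t}+(J^h_{s,t}-\Xi_{s,t}). \tag{4.5}$$
Hence $L(\ell)\le L_0+C+C(1+L(\ell))\ell^{1/2}$. So $L(\ell_0)\le C(1+L_0)$ for a small fixed $\ell_0$.

If $t-s>\ell_0$, cut $[s,t]$ into a bounded number of pieces, each of which is a single cell or has length at most $\ell_0$. On each piece the increment of $Z$ has conditional mean norm at most $C(1+L_0)$. Thus $\mathbb E_s|Q_{s,t}|\le C(1+L_0)\le C(1+L_0)(t-s)/\ell_0$. ∎

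**Lemma 4.5.** *Let $Z$ be $L$-controlled on $\mathbb T_h$. Let $\mathbb A$ be an adapted tensor-valued process, stopped at $\tau$, such that $\mathbb E_s|B\mathbb A_{s,t}|\le\varepsilon\|B\|(t-s)^\alpha$ on $\mathbb T_h$ for all $\mathcal F_s$-measurable $B$. Then*
$$\mathbb E_s\Big|\sum_rg(Z_r)\mathbb A_{r,r+h}\Big|\le C(1+L)\varepsilon(t-s)^\alpha .$$

**Proof.** Apply Lemma 4.2 to $g(Z_s)\mathbb A_{s,t}$. Its defect is $G_{s,u}\mathbb A_{u,t}$, whose norm has conditional mean at most $C(1+L)\varepsilon(t-s)^{\alpha+1/2}$. The exponent exceeds $1$. ∎

**Lemma 4.6.** *If $Z$ is $L$-controlled on $\mathbb T_{h'}$, then for $s<t$ in $\mathbb T_h$,*
$$\mathbb E_s|I^{h'}_{s,t}(Z)-I^h_{s,t}(Z)|\le C(1+L)h^{1-\alpha}(t-s)^\alpha .$$

**Proof.** Use Lemma 4.3 on $\mathbb T_{h'}$ and the Lipschitz property of $b$. On a cell $[r,r+h]$, the difference equals $g(Z_r)\mathbb U^{h'}_{r,r+h}$ up to an error of conditional mean norm at most $C(1+L)h^{3/2}$. These errors add up to $C(1+L)h^{1/2}(t-s)$, which is within the claimed bound. For the main terms, use (4.2) and Lemma 4.5 with $\mathbb A=\mathbb U^{h'}-\mathbb U^h$. ∎

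**Lemma 4.7.** *Suppose also that $\tau\le\sigma_R(Z^h)$, and that $Z$ and $Z^h$ are $L$-controlled on $\mathbb T_h$. If $P=Z-z_0-I^h(Z)$ satisfies $\mathbb E|P_{s,t}|\le\varepsilon(t-s)^\alpha$ on $\mathbb T_h$, then $\mathbb E|Z_\tau-Z^h_\tau|\le C_L\,\varepsilon$.*

**Proof.** Mark the quantities belonging to $Z^h$ with a tilde, and put $\Delta=Z-Z^h$. Constants may now depend on $L$. If $D\psi$ is bounded and $\theta$-Hölder on bounded sets, then for bounded arguments
$$|\psi(y+v)-\psi(y)-\psi(\tilde y+\tilde v)+\psi(\tilde y)|\le C|v-\tilde v|+C|y-\tilde y||v|^\theta .$$
Apply this to $\phi$ (with exponent $1$) and to $D\phi$ in (4.4), and also to $g$. On $\{u<\tau\}$, where $U_{s,u}$ is bounded, we obtain
$$|S_{s,u}-\tilde S_{s,u}|\le C|Q_{s,u}-\tilde Q_{s,u}|+C|\Delta_s|\big(|Q_{s,u}|+|U_{s,u}|^{1+\theta}\big),$$
$$|G_{s,u}-\tilde G_{s,u}|\le C|Q_{s,u}-\tilde Q_{s,u}|+C|\Delta_s|\big(|Q_{s,u}|^\theta+|U_{s,u}|^\theta\big).$$

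Consider a grid interval with left endpoint $a$ and length at most $\ell$. On it, define the finite numbers
$$m=\max_t\mathbb E|\Delta_t|,\qquad q=\max_{s<t}\frac{\mathbb E|Q_{s,t}-\tilde Q_{s,t}|}{(t-s)^\alpha}.$$
Condition first at $u$ and then at $s$, noting that $\Delta_s$ is $\mathcal F_s$-measurable. By (4.3), the defect of $\Xi-\tilde\Xi$ has mean norm at most $C(q+m)(t-s)^\kappa$, where
$$\kappa=\min(\alpha+\tfrac12,\,1+\tfrac\theta2)>1 .$$
Subtract the two instances of (4.5) and apply Lemma 4.2. This gives
$$q\le\varepsilon+C(q+m)\ell^{1-\alpha}.$$
The definition of $Q$ gives $m\le C\,\mathbb E|\Delta_a|+q\ell^\alpha$. So for a small fixed $\ell$,
$$m\le C(\varepsilon+\mathbb E|\Delta_a|).$$
The same bound is immediate for a single cell of any length. Iterate over a bounded number of intervals, starting from $\Delta_0=0$. At the last grid point the stopped difference equals $\Delta_\tau$. ∎

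For two processes put
$$d_R(Z,\tilde Z)=\sup\{|Z_t-\tilde Z_t|:\ t\le\sigma_R(Z)\vee\sigma_R(\tilde Z)\}.$$
This is the uniform distance on $[0,1]$ whenever one of them stays in the ball of radius $R$.

**Proposition 4.8.** *Let $Z$ be a process and $P=Z-z_0-I^h(Z)$. Suppose that after stopping at any stopping time $\tau\le\sigma_{R+1}(Z)$,*
$$\mathbb E_s|P_{s,t}|\le\min\{L_0(t-s),\ \varepsilon(t-s)^\alpha\}\quad\text{on }\mathbb T_h .$$
*Then $\mathbb P(d_R(Z,Z^h)>\delta)\le C_{L_0}\varepsilon/\delta$ for $0<\delta\le1$. In particular,*
$$\mathbb P\big(d_R(Z^{h'},Z^h)>\delta\big)\le Ch^{1-\alpha}/\delta. \tag{4.6}$$

**Proof.** Let
$$\tau=(\sigma_R(Z)\vee\sigma_R(Z^h))\wedge\inf\{t:|Z_t-Z^h_t|>\delta\}.$$
Before $\tau$, both processes lie in the ball of radius $R+1$. Both are controlled by Lemma 4.4, so Lemma 4.7 applies. By right continuity, $|Z_\tau-Z^h_\tau|\ge\delta$ on $\{d_R>\delta\}$. Markov's inequality gives the first claim.

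For $Z=Z^{h'}$, the hypothesis holds with $\varepsilon=Ch^{1-\alpha}$ and $L_0=C$. This follows from Lemmas 4.4 and 4.6, since $h\le t-s$. ∎

## 5. Wong–Zakai type SDE in Banach spaces

We first give a meaning to the limit equation
$$dX=f(U_-,X_-)\,dU+b(U,X)\,dt,\qquad X_0=x_0, \tag{5.1}$$
for a Lévy driver $U$. Time-dependent coefficients are covered by adding $t$ as a coordinate of $U$.

**Definition 5.1.** A process $Z=(U,X)$ *solves* (5.1) if the following hold for each $R$.

1. $I^{1/n}(Z)\to Z-z_0$ uniformly on $[0,\sigma_R(Z)]$ in probability.
2. There is an $L$ such that $Z$, stopped at any stopping time $\tau\le\sigma_R(Z)$, is $L$-controlled on every $\mathbb T_{1/n}$.

Thus the integral is the limit of left-point Riemann sums. When $E$ and $F$ are Hilbert spaces, the Itô isometry shows that the usual strong solution has both properties.

**Theorem 5.2.** *For every Lévy driver, (5.1) has a unique solution $Z$, and*
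$$\mathbb P\big(d_R(Z,Z^{1/n})>\delta\big)\le Cn^{\alpha-1}/\delta,\qquad0<\delta\le1. \tag{5.2}$$
*If $f$, $Df$, $D^2f$ and $b$ are bounded, the solution almost surely does not explode.*

**Proof.** Let $Y^m=Z^{1/m!}$. By (4.6) and the Borel–Cantelli lemma, almost surely $\sum_md_R(Y^m,Y^{m+1})<\infty$ for all integers $R$.

Fix such an outcome and an $R$. Choose $m$ with $\sum_{k\ge m}d_{R+2}(Y^k,Y^{k+1})<1$, and put $t_R=\sigma_{R+1}(Y^m)$. By induction, every $Y^k$ with $k\ge m$ is within $1$ of $Y^m$ on $[0,t_R]$ and has $\sigma_{R+2}(Y^k)\ge t_R$. So $Y^k$ converges uniformly on $[0,t_R]$. Either $t_R=1$, or the limit has norm greater than $R$ at $t_R$. The limit therefore defines a process $Z$, and $Y^k\to Z$ uniformly on each $[0,\sigma_R(Z)]$.

Let $\tau\le\sigma_R(Z)$ be a stopping time. Almost surely, $\tau\wedge\sigma_{R+1}(Y^m)=\tau$ for large $m$. Apply Lemmas 4.4 and 4.6 to $Y^m$ stopped at $\tau\wedge\sigma_{R+1}(Y^m)$, and use the conditional Fatou lemma. This gives property 2. It also gives, after stopping at $\tau$,
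$$\mathbb E_s|Z_{s,t}-I^{1/n}_{s,t}(Z)|\le Cn^{\alpha-1}(t-s)^\alpha\quad\text{on }\mathbb T_{1/n}. \tag{5.3}$$
For property 1, take $s=0$, $t=1$, and let $\tau$ be the minimum of $\sigma_R(Z)$ and the first time the error exceeds $\delta$.

Conversely, every solution satisfies (5.3), with a constant depending on its $L$. To see this, apply Lemma 4.6 with $h=1/n$ and $h'=1/(nk)$, and let $k\to\infty$ using property 1 and Fatou's lemma. Proposition 4.8 now gives (5.2), and (5.2) implies uniqueness.

Under the boundedness assumptions, the constants in Lemmas 4.3 and 4.4 do not depend on $R$. Then $\mathbb E|Z_{\sigma_R}|\le C$ uniformly in $R$, so $\mathbb P(\sigma_R<1)\le C/R$. ∎

Let $\Omega_0$ be the event that the solution does not explode. The next result is the invariance principle. The spaces of càdlàg paths on $[0,1]$ carry the Skorokhod topology.

**Theorem 5.3.** *Let $U^n$ be random walks with time step $1/n$ satisfying (3.1) with a common $K$. Let $Z^n$ be the Euler scheme of $U^n$ with mesh $1/n$. Let $Z$ solve (5.1) for a Lévy driver $U$.*

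1. *If $U^n\to U$ in probability, then $Z^n\to Z$ in probability on $\Omega_0$.*
2. *If $U^n\Rightarrow U$ and $\mathbb P(\Omega_0)=1$, then $Z^n\Rightarrow Z$.*

**Proof.** The schemes and the solution are measurable functions of their drivers, so (4.6) and (5.2) are statements about the law of a single driver. By passing to subsequences, or by Skorokhod's representation, we may assume in both cases that $U^n\to U$ almost surely.

Fix $h=1/k$, and put $h_n=\lceil nh\rceil/n$. Let $Z^{n,h_n}$ be the Euler scheme of $U^n$ with mesh $h_n$. Almost surely $U$ is continuous at the points $jh$. Induction on $j$ then gives $Z^{n,h_n}_{jh_n}\to Z^h_{jh}$ for $j<k$. The formula for the scheme inside a cell, together with this continuity, shows that $Z^{n,h_n}\to Z^h$ in the Skorokhod topology, with the same time changes as for $U^n\to U$.

Suppose that $\sup|Z|<R-2$ and $d_R(Z,Z^h)\le\delta\le1$. Then $\sup|Z^{n,h_n}|<R$ for large $n$. So both $d_R(Z,Z^h)$ and $d_R(Z^n,Z^{n,h_n})$ are uniform distances. For a Skorokhod metric $d$ dominated by the uniform distance, (4.6) and (5.2) give
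$$\limsup_n\mathbb P\big(\sup|Z|<R-2,\ d(Z^n,Z)>3\delta\big)\le Ch^{1-\alpha}/\delta .$$
Let $h\to0$ and then $R\to\infty$. ∎

We turn to ordinary differential equations. Let $\gamma(t)=\int_0^t\dot\gamma$ be a random curve, with $\dot\gamma$ a random element of $L^1([0,1];F)$. Assume that:

* its length $\Lambda=\int_0^1|\dot\gamma|$ is square integrable;
* its endpoint $\xi=\gamma(1)$ is centred and satisfies the central limit theorem in $F$.

For centred $\xi$, the central limit theorem is automatic when $F$ is a Hilbert space. Let $W$ be a Wiener process such that $W_1$ has the limiting Gaussian law. Put
$$\eta=\int_0^1\gamma\otimes d\gamma,\qquad A=\mathbb E\eta\in F\hat\otimes_\pi F .$$
For each $n$ take independent copies $\gamma_1,\gamma_2,\dots$ of $\gamma$, which may depend on $n$. Define
$$W^n_t=n^{-1/2}\big(\xi_1+\dots+\xi_{k-1}+\gamma_k(nt-k+1)\big),\qquad\tfrac{k-1}n\le t\le\tfrac kn .$$

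**Theorem 5.4.** *Let $X^n$ solve*
$$\dot X^n=f(W^n,X^n)\dot W^n+b(W^n,X^n),\qquad X_0^n=x_0,$$
*and let $X$ solve*
$$dX=f(W,X)\,dW+\big(b(W,X)+g(W,X)A\big)\,dt,\qquad X_0=x_0 .$$

1. *If $\mathbb P(\Omega_0)=1$, then $X^n$ exists on $[0,1]$ with probability tending to one, and $(W^n,X^n)\Rightarrow(W,X)$ in the uniform topology.*
2. *If $W^n\to W$ uniformly in probability, then $X^n\to X$ uniformly in probability on $\Omega_0$.*
3. *If $W^n$ is the linear interpolation of $W$, then $A=\frac12\mathbb E[W_1\otimes W_1]$, and $\sup_{t\le1}|X^n_t-X_t|=O_{\mathbb P}(n^{\alpha-1})$ on $\Omega_0$.*

**Proof.** Put $U^n_t=W^n_{\lfloor nt\rfloor/n}$, and use the filtration generated by the $\gamma_k$ with $k\le nt$. By Appendix A.3, the $U^n$ are drivers with a common $K$, and $U^n\Rightarrow W$. All Riemann sums in this proof use the drift $b+gA$, which is Lipschitz on bounded sets. Let $Z^n$ be the Euler scheme of $U^n$ with mesh $1/n$.

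*One cell.* Fix $R$. There is a $c>0$ with the following property for large $n$. Start the differential equation for $(W^n,X^n)$ at time $(k-1)/n$ from a point $z$, and suppose that $|z|\le R+1$ and $\Lambda_k\le c\sqrt n$. Then the solution exists throughout the cell and moves by at most $C(1+\Lambda_k)/\sqrt n$. By Taylor's formula its increment over the cell is
$$\frac{\phi(z)\xi_k}{\sqrt n}+\frac{b(z)+g(z)\eta_k}n+\rho_k(z),\qquad|\rho_k(z)|\le C\frac{(1+\Lambda_k)^3}{n^{3/2}} .$$
Set $\rho_k(z)=0$ if either condition fails.

Define $\hat Z=z_0+I^{1/n}(\hat Z)+P$ recursively, where $P$ starts at $0$, is piecewise constant, and jumps at $k/n$ by
$$n^{-1}g(\hat Z_{(k-1)/n})(\eta_k-A)+\rho_k(\hat Z_{(k-1)/n}).$$
Suppose that $\sup|\hat Z|\le R+1$ and $\max_{k\le n}\Lambda_k\le c\sqrt n$. Then $(W^n,X^n)$ exists on $[0,1]$ and agrees with $\hat Z$ at the grid points. Moreover
$$\sup|(W^n,X^n)-\hat Z|\le C\big(1+\max_{k\le n}\Lambda_k\big)/\sqrt n. \tag{5.4}$$
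Since $\mathbb E\Lambda^2<\infty$, we have $\max_{k\le n}\Lambda_k/\sqrt n\to0$ in probability.

*The perturbation.* Stop at any stopping time $\tau\le\sigma_{R+1}(\hat Z)$. The terms $\rho_k$ contribute at most $\varepsilon_n'(t-s)$ to $\mathbb E_s|P_{s,t}|$, where by dominated convergence
$$\varepsilon_n'=Cn^{-1/2}\,\mathbb E\big[(1+\Lambda)^3;\ \Lambda\le c\sqrt n\big]\to0 .$$
As $|\eta|\le\Lambda^2$, we get $\mathbb E_s|P_{s,t}|\le C(t-s)$. So $\hat Z$ is $C$-controlled by Lemma 4.4.

Put $\mathbb A_t=n^{-1}\sum_{k\le nt}(\eta_k-A)$. The strong law of large numbers in $F\hat\otimes_\pi F$ and uniform integrability give
$$a_m:=\frac1m\,\mathbb E\max_{k\le m}\Big|\sum_{i\le k}(\eta_i-A)\Big|\to0 .$$
Thus the stopped $\mathbb A$ satisfies the hypothesis of Lemma 4.5 with
$$\varepsilon_n''=\max_{m\le2n}(m/n)^{1-\alpha}a_m\to0 .$$
Lemma 4.5 and Proposition 4.8 yield
$$\mathbb P\big(d_R(\hat Z,Z^n)>\delta\big)\le C(\varepsilon_n'+\varepsilon_n'')/\delta. \tag{5.5}$$
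By (5.4) and (5.5), $\sup|(W^n,X^n)-Z^n|\to0$ in probability on $\{\sup|Z^n|\le R\}$, for each $R$. The limit $(W,X)$ is continuous, so parts 1 and 2 follow from Theorem 5.3.

*The rate.* For linear interpolation, $\xi$ is Gaussian, $\eta=\frac12\xi\otimes\xi$, and $\varepsilon_n'\le Cn^{-1/2}$. If $\xi'$ is an independent copy of $\xi$, then $\xi+\xi'$ and $\xi-\xi'$ are independent and identically distributed, and
$$2(\eta-A)=\mathbb E\big[(\xi+\xi')\otimes(\xi-\xi')\,\big|\,\xi\big].$$
Doob's inequality, Jensen's inequality and Corollary 2.4 give
$$\mathbb E\max_{k\le m}\Big|B\sum_{i\le k}(\eta_i-A)\Big|\le C\|B\|m^\alpha .$$
So in (5.5) we may replace $\varepsilon_n''$ by $Cn^{\alpha-1}$.

At the grid points, $Z^n$ equals the Euler scheme of $W$ with mesh $1/n$, to which (5.2) applies. While the schemes stay bounded, their difference inside the cells and the right side of (5.4) are $O(n^{\alpha-1})$ almost surely. This is because $W$ is Hölder continuous of order $1-\alpha<\frac12$. Part 3 follows. ∎

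We now drop the standing assumption on $E$ and prove the converse. That an area may diverge for a large tensor norm is the phenomenon that exactness excludes in [15]. The following construction realizes it inside any space containing the trace classes.

**Theorem 5.5.** *Suppose that $E$ contains $S_1^n$ uniformly. Then there are a Wiener process $W$ in $\ell_2$ and a bounded smooth $f$, with all derivatives bounded, such that the solutions of (1.1) satisfy*
$$\liminf_n\mathbb P(|X_1^n-c_n|>r)\ge\tfrac1{16}$$
*for every $r>0$ and every sequence $c_n\in E$.*

**Proof.** The Volterra operator on $L^2[0,1]$ has singular values $s_l=2/(\pi(2l-1))$. Choose $m_k$ with $\sum_{l\le m_k}s_l\ge k^3$. By the law of large numbers, we can choose $d_k$ so large that the following holds with probability at least $\frac12$: two independent $d_k\times m_k$ matrices with i.i.d. $N(0,1/d_k)$ entries both have all $m_k$ singular values at least $\frac12$.

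Identify $\ell_2$ with $\bigoplus_k(\mathbb R^{d_k}\oplus\mathbb R^{d_k})$. Take independent standard Brownian motions $\beta^k,\tilde\beta^k$ in $\mathbb R^{d_k}$, and let
$$W=\big(k^{-1}d_k^{-1/2}(\beta^k,\tilde\beta^k)\big)_k .$$
With $c$ and $u_n$ from Definition 2.1, define
$$B\big((x_k,y_k)_k,(x_k',y_k')_k\big)=\sum_ku_{d_k}(x_ky_k'^{\,T}).$$
Then $\|B\|\le1$ by the Cauchy–Schwarz inequality. Put $Y^n=\int_0^1B(W^n,dW^n)$.

Let $s_l^{(n)}$ be the singular values of the $n\times n$ matrix $n^{-1}(1_{i<j}+\frac121_{i=j})$, in decreasing order. The associated step kernels converge in $L^2([0,1]^2)$ to the Volterra kernel, so $s_l^{(n)}\to s_l$ for each $l$. By rotation invariance of Gaussian vectors, $Y^n$ has the law of
$$\sum_k\sum_{l\le n}k^{-2}s_l^{(n)}\,u_{d_k}(G_{kl}\tilde G_{kl}^T),$$
where the $G_{kl},\tilde G_{kl}$ are independent $N(0,I/d_k)$ vectors in $\mathbb R^{d_k}$. The summands are independent and symmetric.

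Fix $k$ and retain only the terms with this $k$ and $l\le m_k$. For large $n$, with probability at least $\frac12$ their sum has norm at least
$$\frac c{4k^2}\sum_{l\le m_k}s_l^{(n)}\ge\frac{ck}5 .$$
Adding an independent symmetric vector at most halves a tail probability. Since $k$ is arbitrary, $\liminf_n\mathbb P(|Y^n|>r)\ge\frac14$ for every $r$. As $Y^n$ is symmetric, $\liminf_n\mathbb P(|Y^n-c_n|>r)\ge\frac18$ for every sequence $c_n$.

Finally choose $R$ with $\mathbb P(\sup_{t\le1}|W_t|>R)\le\frac1{16}$. Let $\chi$ be smooth, compactly supported and equal to $1$ on $[0,R^2]$. Take $f(w,x)=\chi(|w|^2)B(w,\cdot)$. Then $X_1^n=x_0+Y^n$ outside an event of probability at most $\frac1{16}$. ∎

**Proof of Theorem 1.2.** Assume (a). Theorems 5.2 and 5.4 give (b), the limit equation and the rate. There is no explosion, because $f$, $Df$, $D^2f$ and $gA$ are bounded. Clearly (b) implies (c), and (c) implies (a) by Theorem 5.5. ∎

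**Remark 5.6.** The converse uses the dependence of $f$ on the noise. Equivalently, it produces an autonomous equation on $\ell_2\times E$. Stationarity of the increments is used in Corollary 2.4. We do not know whether condition (a) suffices for arbitrary Hilbert space-valued semimartingale drivers.

**Example 5.7** (Spaces). Suppose that $E$ has type $p\in(1,2]$. The diagonal of $S_1^n$ is $\ell_1^n$, so (a) holds. Moreover $L^2(\Omega;E)$ has type $p$, which gives $\lambda_N\le CN^{1/p}$. Any $\alpha\in(1/p,1)$ may therefore be used. This covers all superreflexive spaces, and also nonreflexive spaces of nontrivial type.

In a Banach lattice of finite cotype,
$$\Big\|\sum_{i,j}\epsilon_i\epsilon_j'x_{ij}\Big\|_{L^2}\asymp\Big|\Big(\sum_{i,j}|x_{ij}|^2\Big)^{1/2}\Big|$$
(see [21] and [9, Chapter 7]). The right side is unchanged by changing the signs of individual $x_{ij}$. For the matrix units in $S_1^n$, the left side equals $n$. After multiplying the units by the entries of a Hadamard matrix, it equals $n^{3/2}$. So these lattices and their subspaces satisfy (a). In particular the theorems hold in $L^1$, in $\ell_1$ and in the Sobolev spaces $W^{k,1}$.

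The theorem fails in $S_1$, and in the reflexive space $(\bigoplus_nS_1^n)_{\ell_2}$. It also fails in $c_0$ and $C[0,1]$, which contain every finite-dimensional space almost isometrically.

**Example 5.8** (Correction terms). Integration by parts shows that the symmetric part of $A$ is $\frac12\mathbb E[\xi\otimes\xi]$. Every antisymmetric part occurs. Indeed, write a nonzero antisymmetric tensor as
$$\sum_i\mu_i(x_i\otimes y_i-y_i\otimes x_i),$$
with unit vectors $x_i,y_i$, with $\mu_i\ge0$, and with $\mu=\sum_i\mu_i<\infty$. Choose $i$ with probability $\mu_i/\mu$. Let $\gamma$ run around the parallelogram with sides $\sqrt\mu\,x_i$ and $\sqrt\mu\,y_i$, and then straight to $\xi$. The antisymmetric part of $A$ is then the given tensor.

**Example 5.9** (Markov chains). Let $(y_k)$ be an irreducible Markov chain on a countable set, started at a state whose return time $T$ is square integrable. Let $v$ be a bounded function with values in a Hilbert space $F$, centred for the stationary law. Drive (1.1) by the linear interpolation of $n^{-1/2}\sum_{k\le nt}v(y_k)$, with $f$ as in Theorem 1.2(b) and $E$ satisfying (a).

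The excursions give i.i.d. curves with $\Lambda\le T\sup|v|$ and centred endpoint $\xi=\sum_{k\le T}v(y_k)$. Here
$$A=\mathbb E\Big[\sum_{j<k\le T}v(y_j)\otimes v(y_k)+\tfrac12\sum_{k\le T}v(y_k)\otimes v(y_k)\Big].$$
Equation (1.1) is invariant under reparametrization. The number of excursions completed by step $nt$, divided by $n$, tends to $t/\mathbb ET$ uniformly. So the solutions converge in law to $X_{t/\mathbb ET}$, where $X$ is the limit in Theorem 5.4 with $b=0$.

## Appendix

### A.1 Tensor products

The projective tensor product $F\hat\otimes_\pi F$ is a separable Banach space in which $|w\otimes w'|=|w||w'|$. Every bounded bilinear map on $F\times F$ extends to a linear map on it with the same norm. Every element is an absolutely convergent sum of elementary tensors. See [22, Chapter 2].

### A.2 The trace norm

The singular value decomposition gives the following facts.

* $\|a\|_{S_1}=\max\langle O,a\rangle$, the maximum being over orthogonal matrices. The dual norm is the operator norm.
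* The norm of a linear map on $S_1^N$ is its supremum over the matrices $xy^T$ with $|x|=|y|=1$.
* If $V,V'$ are injective with all singular values at least $\frac12$, then $\|VaV'^{\,T}\|_{S_1}\ge\frac14\|a\|_{S_1}$.

### A.3 Sums of independent vectors

For independent centred vectors $Y_i$ and independent signs $\epsilon_i$, the $L^2$ norms of $\sum Y_i$ and $\sum\epsilon_iY_i$ differ by a factor of at most $2$ [16, Chapter 6].

Let $\xi$ be centred and square integrable, and let it satisfy the central limit theorem in $F$. Let $S_m$ be the partial sums of independent copies. Then $\sup_m\mathbb E|S_m|/\sqrt m<\infty$ [16, Chapter 10], and $\operatorname{Var}|S_m|\le4m\,\mathbb E|\xi|^2$ [16, Chapter 6]. Hence $\|S_m\|_{L^2}\le K\sqrt m$ for some $K$. Moreover $n^{-1/2}S_{\lfloor nt\rfloor}$ converges in law to the corresponding Wiener process [11].

## References

1. E. Breuillard, P. Friz and M. Huesmann, From random walks to rough paths, *Proc. Amer. Math. Soc.* 137 (2009).
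2. Z. Brzeźniak and A. Carroll, Approximations of the Wong–Zakai type for stochastic differential equations in M-type 2 Banach spaces with applications to loop spaces, *Séminaire de Probabilités XXXVII*, Lecture Notes in Math. 1832 (2003).
3. I. Chevyrev, Random walks and Lévy processes as rough paths, *Probab. Theory Related Fields* 170 (2018).
4. A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, *Appl. Math. Res. Express* (2008).
5. S. Dereich, Rough paths analysis of general Banach space-valued Wiener processes, *J. Funct. Anal.* 258 (2010).
6. P. Friz, A. Hocquet and K. Lê, Rough stochastic differential equations, arXiv:2106.10340.
7. A. Ganguly, Wong–Zakai type convergence in infinite dimensions, *Electron. J. Probab.* 18 (2013), no. 31.
8. M. Gubinelli, Controlling rough paths, *J. Funct. Anal.* 216 (2004).
9. T. Hytönen, J. van Neerven, M. Veraar and L. Weis, *Analysis in Banach Spaces, Volume II*, Springer, 2017.
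10. A. Kalinichenko, An approach to stochastic integration in general separable Banach spaces, *Potential Anal.* 50 (2019).
11. J. Kuelbs, The invariance principle for Banach space valued random variables, *J. Multivariate Anal.* 3 (1973).
12. T. Kurtz and P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, *Ann. Probab.* 19 (1991).
13. T. Kurtz and P. Protter, Weak convergence of stochastic integrals and differential equations II: infinite dimensional case, Lecture Notes in Math. 1627 (1996).
14. K. Lê, Stochastic sewing in Banach spaces, arXiv:2105.09364.
15. M. Ledoux, T. Lyons and Z. Qian, Lévy area of Wiener processes in Banach spaces, *Ann. Probab.* 30 (2002), 546–578.
16. M. Ledoux and M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
17. T. Lyons, Differential equations driven by rough signals, *Rev. Mat. Iberoamericana* 14 (1998).
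18. S. Nakao and Y. Yamato, Approximation theorem on stochastic differential equations, *Proc. Internat. Sympos. on Stochastic Differential Equations (Kyoto, 1976)*, Wiley, 1978.
19. J. van Neerven, M. Veraar and L. Weis, Stochastic evolution equations in UMD Banach spaces, *J. Funct. Anal.* 255 (2008), 940–993.
20. G. Pisier, Sur les espaces de Banach qui ne contiennent pas uniformément de $\ell^1_n$, *C. R. Acad. Sci. Paris* 277 (1973).
21. G. Pisier, Some results on Banach spaces without local unconditional structure, *Compositio Math.* 37 (1978).
22. R. Ryan, *Introduction to Tensor Products of Banach Spaces*, Springer, 2002.
23. D. Stroock and S. R. S. Varadhan, On the support of diffusion processes with applications to the strong maximum principle, *Proc. Sixth Berkeley Sympos.* III (1972), 333–359.
24. H. Sussmann, Limits of the Wong–Zakai type with a modified drift term, in *Stochastic Analysis*, Academic Press, 1991, 475–493.
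25. E. Wong and M. Zakai, On the relation between ordinary and stochastic differential equations, *Internat. J. Engrg. Sci.* 3 (1965), 213–229.
26. M. Yor, Sur les intégrales stochastiques à valeurs dans un espace de Banach, *Ann. Inst. H. Poincaré Sect. B* 10 (1974).
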